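\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Zilber--Pink for rational curves]{The Zilber--Pink conjecture for rational curves in a product of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C\subset Y(1)^n$ be a curve of geometric genus zero over $\bar{\Q}$ which lies in no proper special subvariety.
We show that only finitely many points of $C$ lie on special subvarieties of codimension at least two.
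\end{abstract}

\maketitle

\section{Introduction}

Let $Y(1)=\mathbb{A}^1$ be the $j$-line and $\Phi_N$ the modular polynomial of level $N$. A subvariety of $Y(1)^n$ is called special if it is an irreducible component of a locus cut out by equations of two kinds: $\Phi_N(x_i,x_j)=0$ with $i\neq j$, and $x_i=\alpha$ with $\alpha$ a singular modulus. Andr\'e \cite{An} showed that an irreducible plane curve with infinitely many special points is special. Pila \cite{Pi} went on to prove the Andr\'e--Oort conjecture for $Y(1)^n$.

For a curve, the conjectures of Zilber \cite{Zi} and Pink \cite{Pk} predict much more:

\begin{Conj}\label{ZP}
Let $C\subset Y(1)^n$ be an irreducible curve which lies in no proper special subvariety. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.
\end{Conj}

Habegger and Pila \cite{HP1} proved this for asymmetric curves over $\bar{\Q}$, that is, when the non-constant coordinates have distinct degrees, with at most one repetition. Daw and Orr \cite{DO} proved it for curves over $\bar{\Q}$ whose closure contains $(\infty,\dots,\infty)$. Further cases, in which the curve has to pass through a point of a prescribed kind, are treated in \cite{Pa} and \cite{DOP}. Here we settle the conjecture for all rational curves over $\bar{\Q}$, as a special case of the following theorem.

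\begin{Thm}\label{main}
Let $C$ be as in Conjecture \ref{ZP} and defined over $\bar{\Q}$. Let $X$ be its smooth projective model, and $D_i$ the divisor of poles of the $i$-th coordinate on $X$. Assume that there is an index $i_0$ with the following property: whenever $i,j\neq i_0$ and $\deg D_i=\deg D_j$, the class of $D_i-D_j$ in the Jacobian of $X$ has finite order. Then Conjecture \ref{ZP} holds for $C$.

In particular, it holds for every curve of geometric genus zero over $\bar{\Q}$.
\end{Thm}

Asymmetric curves satisfy the assumption. So does the curve
\[
T\longmapsto(1+T,\ 1-T,\ 1+T^{-1},\ 1-T^{-1}),
\]
whose coordinates all have degree $1$ and whose points at infinity are $(\infty,\infty,1,1)$ and $(1,1,\infty,\infty)$.

\begin{Rem}
Unlike \cite{DO}, \cite{Pa} and \cite{DOP}, we make no use of $G$-functions. We multiply the scalar by which an isogeny acts on discriminants by the value of a function with divisor a multiple of $D_i-D_j$. This gives an algebraic number of very small height, to which transcendence measures apply. No such function exists when $D_i-D_j$ has infinite order, and for this reason we do not obtain Conjecture \ref{ZP} for all curves of positive genus.
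\end{Rem}

The proof has three steps, which we now outline.

The first and main step is a height bound. Let $X$ be a smooth projective geometrically connected curve over a number field $k$, and let $f,g\in k(X)$ have divisors of poles $D_f,D_g$. We call the pair $(f,g)$ \emph{admissible} if
\begin{enumerate}
\item $f$ is not constant,
\item $\Phi_N(f,g)\neq0$ in $k(X)$ for every $N\geq1$, and
\item $D_f-D_g$ has non-zero degree, or a positive multiple of it is principal.
\end{enumerate}
We write $h$ for the absolute logarithmic height.

\begin{Prop}\label{height}
Let $(f,g)$ be admissible. There is a constant $c$ with the following property. If $s\in X(\bar{k})$ is not a pole of $f$ or $g$, and $\Phi_N(f(s),g(s))=0$, then
\[
h(f(s))\leq c\,\bigl([k(s):k]\log 3N\bigr)^c.
\]
\end{Prop}

This is proved in Section \ref{pfheight}, after a study of isogenies place by place in Section \ref{local}. When $\deg f\neq\deg g$, the stronger bound $O(\log 3N)$ is due to Habegger \cite{Ha} (see also \cite{HP1}). What is new is the case of equal degrees.

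The second step, in Section \ref{pfdegree}, converts the height bound into a lower bound for degrees. A single modular relation is enough for this.

\begin{Thm}\label{degree}
Let $(f,g)$ be admissible. There are $c,\delta>0$ such that
\[
[k(s):k]\geq cN^{\delta}
\]
for all $s$ and $N$ as in Proposition \ref{height} for which $f(s)$ is not a singular modulus.
\end{Thm}

The third step, in Section \ref{pfmain}, deduces Theorem \ref{main} by the point-counting method of Pila and Zannier, along the lines of \cite{HP1} and \cite{HP2}.

\section{Local study of an isogeny}\label{local}

We use the following notation.
\begin{enumerate}
\item $K$ is a number field. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, the field $\CC_v$ is the completed algebraic closure of $K_v$, and $n_v=[K_v:\Q_v]/[K:\Q]$. Thus $h(\alpha)=\sum_v n_v\log^+|\alpha|_v$. For $\alpha\in K^\times$ we have Liouville's inequality $\log|\alpha|_v\geq-[K:\Q]h(\alpha)$.
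\item $\varphi:E_1\to E_2$ is an isogeny of degree $N$ of elliptic curves over $K$, and $j_i=j(E_i)$.
\item For an elliptic curve $E$ with a non-zero invariant differential $\omega$ and corresponding discriminant $\Delta(E,\omega)$, we put $\delta_E=\Delta(E,\omega)\omega^{\otimes12}$. This is independent of $\omega$.
\item $\lambda\in K^\times$ and $\rho_v>0$ are defined by
\[
\varphi^*\delta_{E_2}=\lambda\,\delta_{E_1},\qquad
\rho_v=|\lambda|_v\,\frac{\max(1,|j_2|_v)}{\max(1,|j_1|_v)}.
\]
\item $\Delta(q)=q\prod_{n\geq1}(1-q^n)^{24}$, and $\cF$ is the standard closed fundamental domain for $\mathrm{SL}_2(\Z)$.
\end{enumerate}

Potentially good reduction is an isogeny invariant. Hence at a finite place $|j_1|_v>1$ if and only if $|j_2|_v>1$, and there are three kinds of places to consider. The estimates for $\rho_v$ below are a local form of Faltings' comparison of the heights of isogenous abelian varieties \cite{Fa}.

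\subsection*{Places of potentially good reduction}

\begin{Prop}\label{good}
If $v$ is finite and $|j_1|_v\leq1$, then $|N|_v^{12}\leq\rho_v\leq1$.
\end{Prop}

\begin{proof}
Pass to a finite extension of $K_v$ over which both curves have good reduction, and let $\omega_1,\omega_2$ be N\'eron differentials. Then $\varphi^*\omega_2=\alpha\omega_1$ with $\alpha$ integral, and the dual isogeny shows that $N/\alpha$ is integral. The discriminants are units, so $\rho_v=|\alpha|_v^{12}$.
\end{proof}

\subsection*{Places of potentially multiplicative reduction}

\begin{Prop}\label{mult}
Let $v$ be finite with $|j_1|_v>1$, and let $q_1,q_2$ be the Tate parameters of $E_1,E_2$. There is an integer $\xi$ dividing $N$ such that
\[
\lambda=\xi^{12}\frac{\Delta(q_2)}{\Delta(q_1)},\qquad \xi^2=N\,\frac{\log|q_2|_v}{\log|q_1|_v}.
\]
Moreover $|N|_v^{12}\leq\rho_v\leq1$.
\end{Prop}

\begin{proof}
Identify $E_i(\CC_v)$ with $\CC_v^\times/q_i^{\Z}$, so that $\delta_{E_i}=\Delta(q_i)(dz/z)^{\otimes12}$. By \cite{Ta}, the isogeny is induced by $z\mapsto z^\xi$, where $\xi,\xi'$ are integers with $q_1^\xi=q_2^{\xi'}$ and $\xi\xi'=N$. This gives both formulas. As $|\Delta(q_i)|_v=|j_i|_v^{-1}$, we get $\rho_v=|\xi|_v^{12}$.
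\end{proof}

At these places we shall also need to know that the period of a fixed Tate curve is not too close to algebraic numbers. Its transcendence is a theorem of Bertrand \cite{Be}. We prove a crude quantitative version, using an interpolation determinant in the manner of Laurent \cite{La}.

\begin{Lem}\label{period}
Let $E_0:\wp'^2=4\wp^3-g_2\wp-g_3$ be an elliptic curve over a number field $k$, and let $v$ be a finite place with $|j(E_0)|_v>1$. Let $\psi:\CC_v^\times\to E_0(\CC_v)$ be a Tate uniformization, and define $w\in\CC_v^\times$ by $\psi^*(d\wp/\wp')=w\,dz/z$. There is a constant $c$ such that
\[
\log|w-\beta|_v\geq-c\,(dB)^c
\]
for all $d,B\geq1$ and all algebraic $\beta\in\CC_v$ of degree at most $d$ and height at most $B$.
\end{Lem}

\begin{proof}
The constants $c_i>0$ and the implied constants depend only on $E_0$, $k$ and $v$. We may assume that $|\beta|_v=|w|_v$, so $\beta\neq0$. Let $\partial_0$ be the invariant derivation on $E_0$ with $\partial_0\wp=\wp'$; then $\partial_0\wp'=6\wp^2-g_2/2$. On $\Gm\times E_0$ consider the derivation $\partial_y=z\,\partial/\partial z+y\,\partial_0$, where $y$ is a parameter, and the point $A=(-1,\psi(-1))$. Since $\psi(-1)$ has order $2$, we may enlarge $k$ so that $A$ is rational. For a large integer $L$ and $T=c_1L^2$, form the matrix
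\[
M(y)=\bigl(\partial_y^{\,\nu}(z^a\wp^b)(A)\bigr),
\]
with rows indexed by $0\leq\nu\leq T$ and columns by $0\leq a,b<L$.

The proper connected algebraic subgroups of $\Gm\times E_0$ are the trivial group and the two factors, and $\partial_\beta$ is tangent to none of them. By Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}, a non-zero linear combination of the $z^a\wp^b$ therefore vanishes at $A$ along $\partial_\beta$ to order $O(L^2)$, uniformly in $\beta$. So $M(\beta)$ has rank $L^2$ if $c_1$ is large enough. Choose an $L^2\times L^2$ minor $R(y)\in k[y]$ with $R(\beta)\neq0$.

The entries of $M(y)$ have degree at most $T$. Their coefficients have a common denominator $e^{O(T)}$ and conjugates of absolute value at most $e^{O(T\log T)}$. Hence $R$ has degree $O(L^4)$, and its coefficients have a common denominator $e^{O(L^4)}$ and conjugates at most $e^{O(L^4\log L)}$. It follows that
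\begin{gather}
\log|R(\beta)|_v\geq-c_2\,dL^4(B+\log L),\label{Rlower}\\
|R(\beta)-R(w)|_v\leq e^{c_2L^4}|\beta-w|_v.\label{Rdiff}
\end{gather}

We now bound $R(w)$ from above. The columns of $M(w)$ consist of the values at $z=-1$ of the derivatives $(z\,d/dz)^\nu$ of the functions $z^a(\wp\circ\psi)^b$. Let $q_0^{\Z}$ be the kernel of $\psi$, with $|q_0|_v<1$, and put
\[
\theta(z)=(1-z)\prod_{n\geq1}(1-q_0^nz)(1-q_0^n/z).
\]
Both $\theta^2$ and $\theta^2\cdot(\wp\circ\psi)$ are analytic on $\CC_v^\times$ and satisfy $H(q_0z)=z^{-2}H(z)$. So for $r\geq1$ their Gauss norms at the radii $e^{\pm r}$ are at most $e^{O(r^2)}$. The functions $\theta^{2L}z^a(\wp\circ\psi)^b$ are therefore analytic, with norms at most $e^{c_3Lr^2}$ at these radii.

Gaussian elimination with pivots of maximal absolute value replaces them by functions $H_0,\dots,H_{L^2-1}$ such that $H_l$ vanishes to order at least $l$ at $-1$. The change of basis is invertible over the valuation ring of $\CC_v$, so it affects neither the norm bound nor $|R(w)|_v$. The function $H_l/(z+1)^l$ has norm at most $e^{c_3Lr^2-lr}$ at radius $e^r$, and at most $e^{c_3Lr^2}$ at radius $e^{-r}$. By logarithmic convexity,
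\[
|H_l(z)|_v\leq e^{c_3Lr^2-lr/2}\qquad(|z|_v=1).
\]
On a small fixed disc around $-1$, the absolute value of $\theta$ is a non-zero constant. Cauchy's inequality on this disc bounds the entries of the column belonging to $H_l/\theta^{2L}$ by $e^{c_3Lr^2-lr/2+O(L^2)}$. Multiplying over $l$ gives
\[
\log|R(w)|_v\leq c_3L^3r^2-\tfrac14rL^2(L^2-1)+O(L^4).
\]
With $r=L/(8c_3)$ and $L$ large, this is at most $-c_4L^5$.

Finally take $L=\lceil c_5(dB)^2\rceil$ with $c_5$ large. Then $|R(w)|_v<|R(\beta)|_v$ by \eqref{Rlower}, so $|R(\beta)-R(w)|_v=|R(\beta)|_v$. The lemma follows from \eqref{Rlower} and \eqref{Rdiff}.
\end{proof}

\subsection*{Archimedean places}

Let $v$ be archimedean. Write $E_i(\CC)=\CC/(\Z+\Z\tau_i)$ with $\tau_i\in\cF$, and put $q_i=e^{2\pi\sqrt{-1}\tau_i}$. The isogeny is multiplication by a complex number $\xi$, and
\begin{equation}\label{matrix}
\xi=a+b\tau_2,\qquad \xi\tau_1=a'+b'\tau_2,\qquad ab'-a'b=N
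\end{equation}
for some integers $a,b,a',b'$.

\begin{Prop}\label{arch}
We have
\[
\lambda=\xi^{12}\frac{\Delta(q_2)}{\Delta(q_1)},\qquad \frac N\xi=b'-b\tau_1,\qquad 1\leq|\xi|\leq N.
\]
Moreover $|a|,|b|,|b'|\leq2N$ and $|a'|\leq5N^2$, and $|\log\rho_v|\leq12\log N+O(1)$ with an absolute implied constant.
\end{Prop}

\begin{proof}
The first formula holds because $\delta_{E_i}=\Delta(q_i)(2\pi\,dz)^{\otimes12}$, and the second follows from \eqref{matrix}. For $\tau\in\cF$, non-zero elements of $\Z+\Z\tau$ have absolute value at least $1$. Applying this to $\xi$ and $N/\xi$ gives $1\leq|\xi|\leq N$.

The imaginary part of $\xi$ gives $|b|\leq2N/\sqrt3$. The real parts of $\xi$ and $N/\xi$ then bound $a$ and $b'$. If $b\neq0$, then $|a'|\leq|ab'|+N$. If $b=0$, then $a'=\mathrm{Re}(a\tau_1-b'\tau_2)$. The last assertion holds because $|\Delta|\max(1,|j|)$ lies between two positive constants on $\cF$.
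\end{proof}

Adding up Propositions \ref{good}, \ref{mult} and \ref{arch}, we arrive at the following estimate.

\begin{Cor}\label{sum}
We have $\sum_vn_v|\log\rho_v|\leq24\log N+O(1)$, with an absolute implied constant.
\end{Cor}

\section{Proof of Proposition \ref{height}}\label{pfheight}

Two transcendence theorems enter the proof. The first is the Ax--Schanuel theorem for $j$ and its derivatives, in the case of a curve.

\begin{Thm}[Pila--Tsimerman \cite{PT}]\label{AS}
Let $f_1,\dots,f_r$ be non-constant rational functions on an irreducible complex curve $X$, with $\Phi_N(f_i,f_l)\neq0$ for all $N$ and all $i\neq l$. Let $\tau_1,\dots,\tau_r$ be holomorphic functions on a disc in $X$ with $j(\tau_i)=f_i$. Then the $3r$ functions $\tau_i$, $j'(\tau_i)$, $j''(\tau_i)$ are algebraically independent over $\CC(X)$.
\end{Thm}

The second is a weak form of the known lower bounds for linear forms in logarithms on commutative algebraic groups.

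\begin{Thm}[Philippon--Waldschmidt \cite{PW}, Hirata-Kohno \cite{HK}]\label{LF}
Let $G$ be a connected commutative algebraic group over $\bar{\Q}\subset\CC$, with a fixed basis of its Lie algebra. Let $(u_1,\dots,u_r)\in\mathrm{Lie}\,G(\CC)$ be a vector whose exponential lies in $G(\bar{\Q})$. There is a constant $c$ with the following property. If $\beta_1,\dots,\beta_r$ lie in a number field of degree at most $d$ and have height at most $B$, where $B\geq1$, and if $\Lambda=\sum\beta_iu_i\neq0$, then
\[
\log|\Lambda|\geq-c\,(dB)^c.
\]
\end{Thm}

In the cited papers one excludes vectors lying in the Lie algebra of an algebraic subgroup on which the linear form vanishes. This condition is automatic when $\Lambda\neq0$.

Let $f,g,s,N$ be as in Proposition \ref{height}, and put $d=[k(s):k]$. In this section $i=\sqrt{-1}$. The exponent $c$ and all implied constants depend only on $k,X,f,g$, and $c$ may change from line to line. We are free to replace $k$ by a fixed finite extension.

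Choose elliptic curves $E_1,E_2$ over $k(s)$ with $j_1=f(s)$ and $j_2=g(s)$, and an isogeny $\varphi:E_1\to E_2$ of degree $N$ over $\bar k$. Galois acts on the lattice $\mathrm{Hom}_{\bar k}(E_1,E_2)$, of rank at most $2$, through a group of order at most $12$. Hence $\varphi$ is defined over a field $K\supset k(s)$ with $[K:\Q]\ll d$, and the notation of Section \ref{local} applies.

Suppose that $\deg f\neq\deg g$. We recall Habegger's argument. The product formula for $\lambda$ and Corollary \ref{sum} give $|h(f(s))-h(g(s))|\ll\log3N$. On the other hand $h(g(s))/h(f(s))$ tends to $\deg g/\deg f\neq1$ as $h(f(s))\to\infty$. Thus $h(f(s))\ll\log3N$.

From now on we assume that $\deg f=\deg g$. Then $g$ is not constant, and there are $m\geq1$ and $F\in k(X)^\times$ with $\mathrm{div}\,F=m(D_f-D_g)$. Put
\[
\mu=\lambda^mF(s)\in K^\times.
\]

\begin{Lem}\label{small}
We have $h(\mu)\ll\log3N$.
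\end{Lem}

\begin{proof}
Both $-\log|F|_v$ and $m(\log^+|f|_v-\log^+|g|_v)$ are local heights for the divisor $m(D_f-D_g)$. Their difference is bounded by a constant which depends only on the place of $k$ below $v$, and which is zero for almost all such places \cite[Chapter 2]{BG}. At the point $s$ this difference is $m\log\rho_v-\log|\mu|_v$. Now apply Corollary \ref{sum}.
\end{proof}

Fix a pole $P$ of $f$, of order $e_1$. We may assume that $P\in X(k)$, and we choose a local parameter $t\in k(X)$ at $P$. Let $S$ be a finite set of places of $k$, containing the archimedean ones, outside which the following hold:
\begin{itemize}
\item $X$ has good reduction, and $t$ reduces to a local parameter at the reduction of $P$;
\item the expansions of $f,g,F$ in $t$ have integral coefficients and unit leading coefficients, and represent these functions on the residue disc of $P$.
\end{itemize}
For $v\notin S$, let $U_v\subset X(\CC_v)$ be that residue disc. For $v\in S$, let $U_v$ be a neighbourhood of $P$ which $t$ maps isomorphically onto a disc of small radius. Below we enlarge $S$ and shrink the $U_v$ with $v\in S$ finitely many times, always independently of $s$. We use the same notation for places of $K$.

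Call a place $v$ of $K$ \emph{close} if $s\in U_v$, and in that case put $\ell_v=-\log|t(s)|_v$. This is finite because $s\neq P$. Extended by zero outside $U_v$, the function $-\log|t|_v$ is a local height for the ample divisor $P$, up to a bounded error at the places in $S$. Hence
\begin{equation}\label{proximity}
h(f(s))\ll1+\sum_{v\text{ close}}n_v\ell_v.
\end{equation}
Since $\sum_{v\in S}n_v\ll1$, it is enough to prove that
\begin{equation}\label{goal}
\sum_{v\notin S,\ v\text{ close}}n_v\ell_v\ll\log3N,\qquad
\ell_v\ll(d\log3N)^c\quad(v\in S\text{ close}).
\end{equation}

Inverting the $q$-expansion of $1/j$ expresses $q$ as a power series $j^{-1}+744j^{-2}+\cdots$ with integer coefficients. Substituting $f$ for $j$, we obtain $Q_1\in k[[t]]$ of order $e_1$. At a close place $|j_1|_v>1$, and $q_1=Q_1(t(s))$. Proposition \ref{mult} or \ref{arch} provides a number $\xi$, depending on $v$, such that
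\begin{equation}\label{mu}
\mu=\xi^{12m}F(s)\left(\frac{\Delta(q_2)}{\Delta(q_1)}\right)^m.
\end{equation}

If $P$ is also a pole of $g$, of order $e_2$, we define $Q_2$ from $g$ in the same way, and $q_2=Q_2(t(s))$ at close places. Comparing orders at $P$, we can then write
\begin{equation}\label{VW}
F\cdot\left(\frac{\Delta(Q_2)}{\Delta(Q_1)}\right)^m=\kappa V,\qquad \frac{Q_2^{e_1}}{Q_1^{e_2}}=uW,
\end{equation}
with $\kappa,u\in k^\times$ and $V,W\in1+tk[[t]]$.

\begin{Lem}\label{nonconstant}
If $P$ is a pole of $g$, then $V\neq1$ and $W\neq1$.
\end{Lem}

\begin{proof}
Embed $k$ in $\CC$. On a small disc near $P$ which does not contain $P$, write $Q_1=e^{2\pi i\tau_1}$ and $Q_2=e^{2\pi i\tau_2}$, so that $j(\tau_1)=f$ and $j(\tau_2)=g$. If $W=1$, then $e_1\tau_2-e_2\tau_1$ is constant. If $V=1$, then the identity $(j')^6=(2\pi i)^6j^4(j-1728)^3\Delta$ shows that $j'(\tau_1)/j'(\tau_2)$ is algebraic over $\CC(X)$. Both conclusions contradict Theorem \ref{AS}.
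\end{proof}

We prove \eqref{goal} by distinguishing three cases.\\

(i) \emph{$P$ is a pole of $g$, and $v$ is a close place with $\xi\in\Z$.} When $P$ is a pole of $g$, this covers all close finite places. By \eqref{mu} and \eqref{VW},
\[
V(t(s))=\beta,\qquad\text{where }\beta=\mu\kappa^{-1}\xi^{-12m}\in K.
\]
As $\xi$ is an integer between $-N$ and $N$, Lemma \ref{small} gives $h(\beta)\ll\log3N$. By Lemma \ref{nonconstant}, the series $V-1$ has a first non-zero coefficient. We enlarge $S$ so that this coefficient is a unit outside $S$. For $v\in S$ we shrink $U_v$ so that $V-1$ vanishes on it only at $P$. Then
\[
0<|\beta-1|_v\ll|t(s)|_v,
\]
with implied constant $1$ if $v\notin S$. For $v\in S$, Liouville's inequality gives $\ell_v\ll d\log3N$.

For $v\notin S$ we have $|q_1|_v=|t(s)|_v^{e_1}$ and $|q_2|_v=|t(s)|_v^{e_2}$, so $\xi^2=Ne_2/e_1$ by Proposition \ref{mult}. Thus $\beta$ is the same element of $K$ for all close places outside $S$. If there is such a place, then $\beta\neq1$ and
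\[
\sum_{v\notin S,\ v\text{ close}}n_v\ell_v\leq h\bigl((\beta-1)^{-1}\bigr)\ll\log3N.
\]

(ii) \emph{$P$ is a pole of $g$, and $v$ is a close place with $\xi\notin\Z$.} Then $v$ is archimedean, and $b\neq0$ in \eqref{matrix}. Put
\[
\Theta=V^{-1/(12m)}\in1+tk[[t]],\qquad G=\log W\in tk[[t]].
\]
We take $U_v$ so small that $\Theta$, $\Theta^{-1}$ and $G$ converge and are bounded on the disc of twice its radius. By \eqref{mu} and \eqref{VW},
\[
\xi=\beta\,\Theta(t(s))
\]
for some $\beta\in\CC$ with $\beta^{12m}=\mu/\kappa$. The number $\beta$ has degree $O(d)$ and height $O(\log3N)$. By Proposition \ref{arch}, both $|\beta|$ and $N/|\beta|$ are $O(N)$.

Fix a logarithm of $u$. The second equation of \eqref{VW} gives
\[
2\pi i(e_1\tau_2-e_2\tau_1-l)=\log u+G(t(s))
\]
for an integer $l$. This integer is bounded, because the real parts of $\tau_1$ and $\tau_2$ are. We multiply by $b$ and substitute $b\tau_2=\xi-a$ and $b\tau_1=b'-N/\xi$. It follows that $t(s)$ is a zero of
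\[
\Psi(t)=2\pi i\left(e_1\beta\,\Theta(t)+\frac{e_2N}{\beta\,\Theta(t)}-l'\right)-b\log u-b\,G(t),
\]
where $l'=e_1a+e_2b'+bl$ is an integer of size $O(N)$.

By Lemma \ref{nonconstant}, $G$ has a finite order $\nu_0\geq1$, which does not depend on $s$. The coefficient of $t^{\nu_0}$ in $\Psi$ has the form $2\pi i\alpha+\alpha'$, with $\alpha,\alpha'$ algebraic and $\alpha'\neq0$. It is non-zero because $\pi$ is transcendental. Hence the first non-zero coefficient $\Lambda$ of $\Psi$ has some index $\nu\leq\nu_0$. In particular, $\Lambda$ is a linear form in $1$, $2\pi i$, $\log u$ whose coefficients lie in $k(\beta)$ and have height $O(\log3N)$. Theorem \ref{LF} for $\mathbb{G}_a\times\Gm^2$ gives
\[
-\log|\Lambda|\ll(d\log3N)^c.
\]
On the other hand, $\Psi=O(N)$ on the larger disc, so $\Psi(t)/t^\nu=\Lambda+O(N|t|)$ on $U_v$. Evaluating at $t(s)\neq0$ yields $|\Lambda|\ll N|t(s)|$. Therefore $\ell_v\ll(d\log3N)^c$.\\

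(iii) \emph{$P$ is not a pole of $g$.} Put $j_0=g(P)$. Let $E_0:\wp'^2=4\wp^3-g_2\wp-g_3$ be an elliptic curve over $k$ with invariant $j_0$, and put $\Delta_0=g_2^3-27g_3^2$. The series $F\cdot\Delta(Q_1)^{-m}$ has order zero; we now write $\kappa$ for its constant term. At a close place $v\in S$, equation \eqref{mu} reads
\begin{equation}\label{mu3}
\mu/\kappa=\xi^{12m}\Delta(q_2)^m\bigl(1+O(|t(s)|_v)\bigr).
\end{equation}

Let $v$ be a close finite place. Then $|g(s)|_v>1$, because $|f(s)|_v>1$. We have $|g|_v\leq1$ on $U_v$ if $v\notin S$. After shrinking $U_v$, the same holds if $v\in S$ and $|j_0|_v\leq1$. So $v\in S$ and $|j_0|_v>1$, and the first sum in \eqref{goal} is empty. Let $q_0$ be the Tate parameter of $E_0$ at $v$, and let $w$ be as in Lemma \ref{period}. Then $\Delta(q_0)=\Delta_0w^{12}$ and $q_2=q_0+O(|t(s)|_v)$. By \eqref{mu3},
\[
\frac{\mu}{\kappa\Delta_0^m\xi^{12m}}=w^{12m}+O(|t(s)|_v).
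\]
Hence some $12m$-th root $\beta$ of the left side satisfies $|\beta-w|_v\ll|t(s)|_v^{1/(12m)}$. Since $\xi$ divides $N$, this root has degree $O(d)$ and height $O(\log3N)$. Lemma \ref{period} gives $\ell_v\ll(d\log3N)^c$.

Let $v$ be a close archimedean place. The ramification indices of $j$ are at most $3$, so $|\tau_2-\tau_0|\ll|t(s)|^{1/3}$ for one of the finitely many $\tau_0\in\cF$ with $j(\tau_0)=j_0$. Let $\Omega_1$ and $\Omega_2=\tau_0\Omega_1$ be a basis of the periods of $d\wp/\wp'$. Then $\Delta(e^{2\pi i\tau_0})=\Delta_0(\Omega_1/2\pi i)^{12}$. As $\xi=a+b\tau_2$ with $|a|,|b|\leq2N$, equation \eqref{mu3} gives
\[
\frac{\mu}{\kappa\Delta_0^m}=\left(\frac{a\Omega_1+b\Omega_2}{2\pi i}\right)^{12m}+O\bigl(N^{12m}|t(s)|^{1/3}\bigr).
\]
Hence, for some $12m$-th root $\beta$ of the left side,
\[
\Lambda=2\pi i\beta-a\Omega_1-b\Omega_2\qquad\text{satisfies}\qquad|\Lambda|\ll N|t(s)|^{1/(36m)}.
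\]
Again $\beta$ has degree $O(d)$ and height $O(\log3N)$. By Schneider's theorem \cite{Sc}, the quotient of a non-zero period of $E_0$ by $\pi$ is transcendental. Since $(a,b)\neq(0,0)$, we get $\Lambda\neq0$. Theorem \ref{LF}, for $\Gm\times E_0^2$ and the vector $(2\pi i,\Omega_1,\Omega_2)$, now gives $\ell_v\ll(d\log3N)^c$.\\

Cases (i) and (ii) establish \eqref{goal} when $P$ is a pole of $g$, and case (iii) does so when it is not. In view of \eqref{proximity}, the proof of Proposition \ref{height} is complete.\hfill$\Box$

\section{Proof of Theorem \ref{degree}}\label{pfdegree}

We use the isogeny theorem of Masser and W\"ustholz, in a form which follows from \cite[Th\'eor\`eme 1.4]{GR}. If two elliptic curves $E_1,E_2$ over a number field $K$ are isogenous over $\bar K$, then they are linked by an isogeny of degree $O([K:\Q]^3\max(1,h(j(E_1)))^2)$, with an absolute implied constant.

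In the absence of complex multiplication, a cyclic isogeny generates the group of homomorphisms and so has the least possible degree. Thus, if $\Phi_N(j_1,j_2)=0$ and $j_1$ is an algebraic number which is not a singular modulus, then
\begin{equation}\label{MW}
N\ll[\Q(j_1,j_2):\Q]^3\max(1,h(j_1))^2.
\end{equation}
For $s$ as in Theorem \ref{degree}, inequality \eqref{MW} and Proposition \ref{height} give $N\ll([k(s):k]\log3N)^c$. The theorem follows, with any $\delta<1/c$.\hfill$\Box$

\begin{Rem}
Let $f,g\in\Q(T)$ be non-constant and satisfy no modular equation. By \cite{An}, only finitely many values of $T$ make both $f$ and $g$ singular moduli. So Theorem \ref{degree} says that, outside a finite set of polynomials independent of $N$, every irreducible factor of the numerator of $\Phi_N(f(T),g(T))$ has degree at least $cN^\delta$.
\end{Rem}

\begin{Rem}
Sorting the points at infinity according to whether one or both coordinates have a pole, and applying a transcendence measure near them, goes back to the work on special points by Andr\'e \cite{An}, K\"uhne \cite{Ku} and Bilu--Masser--Zannier \cite{BMZ}. There the period ratios are quadratic, and serve as the algebraic numbers of small height. In our situation they are in general transcendental, and Lemma \ref{small} supplies a replacement.
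\end{Rem}

\begin{Rem}
A proof of the Zilber--Pink conjecture for curves over $\bar{\Q}$ in the moduli space of principally polarized abelian surfaces has been announced in \cite{OA}. That result concerns a different Shimura variety, and we do not use it.
\end{Rem}

\section{Proof of Theorem \ref{main}}\label{pfmain}

The remaining ingredient is a version of the Pila--Wilkie theorem. Definability refers to the o-minimal structure $\R_{\mathrm{an},\exp}$, in which the restriction of $j$ to $\cF$ is definable \cite{PS}.

\begin{Thm}[{\cite[Corollary 7.2]{HP2}}]\label{count}
Let $Z\subset\R^a\times\R^b$ be definable, with projections $\pi_1,\pi_2$, and let $\epsilon>0$. There is a constant $c'$ with the following property. Let $T\geq1$, and let $\Sigma\subset Z$ be a set such that $\pi_1(\Sigma)$ consists of rational points of multiplicative height at most $T$ and $\#\pi_2(\Sigma)>c'T^\epsilon$. Then there is a continuous path $p:[0,1]\to Z$, real analytic on $(0,1)$, such that $\pi_1\circ p$ is semialgebraic and $\pi_2\circ p$ is not constant.
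\end{Thm}

Let $C$ be as in Theorem \ref{main}, defined over a number field $k$. For a set $I$ of one or two indices, we say that a point $x\in C$ \emph{satisfies $I$} in the following cases:
\begin{itemize}
\item $I=\{i\}$ and $x_i$ is a singular modulus;
\item $I=\{i,j\}$, the coordinates $x_i,x_j$ are not singular moduli, and $\Phi_N(x_i,x_j)=0$ for some $N$.
\end{itemize}
Recall that an isogeny preserves complex multiplication, and that two curves linked by cyclic isogenies of different degrees have complex multiplication. It follows that a point on a special subvariety of codimension at least $2$ satisfies two different sets. So we fix $I\neq I'$, and we must show that the set $\Xi$ of points of $C$ satisfying both is finite.

We may assume that $\Xi$ is not empty. Let $J\subset I$ and $J'\subset I'$ consist of the indices whose coordinates are non-constant on $C$. Since $C$ lies in no proper special subvariety, its constant coordinates are not singular moduli and are pairwise non-isogenous. Hence $J$ and $J'$ are not empty. They are also different. Indeed, if $J=J'$, then this set has just one element because $I\neq I'$. A point of $\Xi$ would then make two constant coordinates isogenous, or one of them a singular modulus.

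The points of $\Xi$ are algebraic, because none of the defining equations holds identically on $C$. We discard the finitely many singular points of $C$, and regard the others as points of $X$.

\begin{Lem}\label{complexity}
There is a constant $c$ with the following property. Let $x\in\Xi$ and $d=[k(x):k]$. Then all coordinates of $x$ have height at most $cd^c$. Moreover, let $z\in\cF^n$ with $j(z)=x$. For each of the sets $I,I'$ there is an integer matrix $\gamma$ of positive determinant, with entries at most $cd^c$ in absolute value, such that
\begin{itemize}
\item[(a)] $z_i=\gamma z_j$, if the set is $\{i,j\}$ with $i<j$;
\item[(b)] $z_i=\gamma z_i$ and $\gamma$ is not scalar, if the set is $\{i\}$.
\end{itemize}
\end{Lem}

\begin{proof}
Suppose that one of the sets is $\{i\}$, and let $\mathfrak{d}$ be the discriminant of the singular modulus $x_i$. Siegel's lower bound for class numbers gives $|\mathfrak{d}|\ll d^3$. The number $x_i$ is an algebraic integer whose conjugates are $O(e^{\pi\sqrt{|\mathfrak{d}|}})$, so $h(x_i)\ll d^2$. The point $z_i$ is a root of a reduced quadratic form $a_2Y^2+a_1Y+a_0$ with coefficients $O(|\mathfrak{d}|)$, and $\left(\begin{smallmatrix}-a_1&-a_0\\a_2&0\end{smallmatrix}\right)$ is a matrix as in (b).

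Suppose instead that both sets have two elements. Then there are two isogenous coordinates $x_i,x_j$ which are not singular moduli, with $i\neq j$ and $i,j\neq i_0$. Indeed, if $I$ and $I'$ both contain $i_0$, we take their other elements. These two coordinates are not both constant on $C$; say the $i$-th is not. By the assumption of Theorem \ref{main}, they form an admissible pair. Theorem \ref{degree} bounds the level of the modular equation between $x_i$ and $x_j$ by $O(d^{1/\delta})$. Proposition \ref{height} then bounds $h(x_i)$ by a polynomial in $d$.

In both cases we have bounded the height of a coordinate which is non-constant on $C$. The heights of the other coordinates are $O(1+h(x_i))$. For a set with two elements, \eqref{MW} now bounds the level $N$ by a polynomial in $d$. The matrix in (a) is then provided by \eqref{matrix} and Proposition \ref{arch}.
\end{proof}

\noindent\textit{Proof of Theorem \ref{main}.}
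By Lemma \ref{complexity} and Northcott's theorem, it suffices to bound $d=[k(x):k]$ for $x\in\Xi$. Let $Z$ be the definable set of all
\[
(\gamma,\gamma',z)\in\mathrm{GL}_2^+(\R)^2\times\cF^n
\]
such that $j(z)\in C$, the matrix $\gamma$ satisfies (a) or (b) for $I$, and $\gamma'$ does so for $I'$. The $d$ conjugates of $x$ over $k$ all lie in $\Xi$. By Lemma \ref{complexity}, they give $d$ points of $Z$ with distinct $z$, for which $(\gamma,\gamma')$ is integral of height at most $cd^c$.

Suppose that $d$ is large. Theorem \ref{count} with $\epsilon=1/(2c)$ gives a real analytic path $(\gamma(r),\gamma'(r),z(r))$ in $Z$, for $0<r<1$. Along it $z(r)$ is not constant, and the entries of $\gamma(r)$ and $\gamma'(r)$ are algebraic over $\R(r)$.

Let $e$ be the number of non-constant coordinates of $C$. For the other indices, $z_i(r)$ is constant. The path $j(z(r))$ in $C$ is not constant. On a suitable subinterval, the $e$ remaining functions $z_i(r)$ are therefore the restrictions to an arc of holomorphic functions $\tau_i$ on a disc in $X$, with $j(\tau_i)=x_i$. By Theorem \ref{AS} and the identity theorem, these $e$ functions $z_i(r)$ are algebraically independent over $\CC$.

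On the other hand, $J$ and $J'$ are non-empty and different. After exchanging them if necessary, we can choose $i\in J\setminus J'$ and $l\in J'$. The relation given by $\gamma'(r)$ makes $z_l(r)$ algebraic over the field generated over $\CC(r)$ by the coordinates other than $z_i(r)$ and $z_l(r)$. The relation given by $\gamma(r)$ then does the same for $z_i(r)$. So the coordinates of $z(r)$ generate a field of transcendence degree at most $1+(e-2)<e$ over $\CC$. This contradiction shows that $d$ is bounded.\hfill$\Box$

\end{document}
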